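# Coulomb particles in a heat bath: the diffusion limit for large data and all times, and the Vlasov–Poisson limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ particles in three dimensions with the unregularized Coulomb force, friction and noise, together with their mean-field equation, the Vlasov–Poisson–Fokker–Planck (VPFP) system. At high friction we prove the diffusion limit of VPFP with the optimal rate $O(\varepsilon)$, uniformly in time, for data of arbitrary size. We then prove propagation of chaos with an algebraic rate that is uniform in both time and $\varepsilon$. At low friction we derive the Vlasov–Poisson equation, for plasmas and for gravity, from point particles with noise of variance $N^{-p}$, $0<p<2/9$. The same proof derives the gravitational VPFP system.

## 1. Introduction

Let $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ and $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Let $g$ be the zero-mean solution of $-\Delta g=\beta(\delta_0-1)$, and let $K=-\nabla g$. The case $\beta>0$ is a plasma and the case $\beta<0$ is gravity. The particles $Z_i=(X_i,V_i)$ start independently with law $f_0$ and obey
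$$
dX_i=aV_i\,dt,\qquad dV_i=\frac aN\sum_{j\ne i}K(X_i-X_j)\,dt-\gamma V_i\,dt+\sqrt{2\gamma}\,dB_i. \tag{1.1}
$$
The formal limit as $N\to\infty$ is the VPFP system
$$
\partial_tf+a\,v\cdot\nabla_xf+aE\cdot\nabla_vf=\gamma\operatorname{div}_v(\nabla_vf+vf),\qquad E=\beta\nabla\Delta^{-1}(\rho-1),\quad \rho=\int f\,dv. \tag{1.2}
$$
For $a=1$, $\gamma=0$ this is the Vlasov–Poisson equation. In the *diffusive scaling* $(a,\gamma)=(\varepsilon^{-1},\varepsilon^{-2})$ one expects $f\to nM$, where $n$ solves the drift–diffusion–Poisson system
$$
\partial_tn=\Delta n-\operatorname{div}(n\bar E),\qquad \bar E=\beta\nabla\Delta^{-1}(n-1),\qquad n(0)=\rho(0). \tag{1.3}
$$

### Previous results

*Diffusion limit.* Poupaud–Soler [18] proved convergence for short times, and El Ghani–Masmoudi [9] treated renormalized solutions without a rate. Estimates uniform in time were obtained by Herda–Rodrigues [12] in two dimensions for large Debye length, and by Addala–Dolbeault–Li–Tayeb [1] for the linearized and one-dimensional problems.

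Zhong [20] proved the optimal bound $O(\varepsilon e^{-t/2}+e^{-ct/\varepsilon^2})$ in $H^2(\mathbb R^3)$ for *small* $H^4$ perturbations of $M$. Blaustein [3] treated large $L^p$ data in dimension $d$. His rate is $\varepsilon^{(p-d)/(p-1)}$, on finite time intervals that grow slowly as $\varepsilon\to0$.

*Mean-field limit with fixed noise.* Bresch–Jabin–Soler [4] derived repulsive VPFP in two dimensions for short times, and listed the non-repulsive case as open. In three dimensions, Feng–Wang [11] and Jiang–Wu [15] obtained short-time results. Jiang–Wu [16] then reached every finite interval $[0,T]$, with rate $C_T^kN^{-e^{-c_TT}/q}$, $q>3$, for the $k$-particle marginal.

These results concern repulsive forces, fixed noise and no friction. For first-order Coulomb dynamics, bounds uniform in time are known [6].

*Vlasov–Poisson.* The two-dimensional equation was derived in [8]. In three dimensions the known derivations require a cutoff of the force [17, 10] (see [13] for the case with noise), monokinetic data [19], or a weaker singularity [21].

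### New results

Write $h=f/M$, $u=h-1$, $m=\int uM\,dv=\rho-1$ and $u^\perp=u-m$. Norms of functions of $(x,v)$ use the measure $M\,dx\,dv$, and $H^s$ means $H^s_xL^2_v$. Set
$$
\|u\|_{X^s}^2=\|u\|_{H^s}^2+\beta^{-1}\|E[u]\|_{H^s}^2,\qquad E[u]=\beta\nabla\Delta^{-1}m.
$$
On the torus, elements of $X^s$ are required to satisfy $\int m=0$. For probability densities, $\|\cdot\|_{TV}$ is the $L^1$ distance.

**Theorem A (large-data diffusion limit).** *Consider the diffusive scaling with $\beta>0$, on $\mathbb T^3$ or $\mathbb R^3$. Let $s\ge1$ be an integer, $0<\lambda<\beta$ and $R>0$. There are $\varepsilon_0,C>0$ with the following property. If $f_0\ge0$, $\|u_0\|_{X^s}\le R$ and $\varepsilon\le\varepsilon_0$, then (1.2) and (1.3) have unique global solutions with $u,\,n-1\in C([0,\infty);X^s)$, and for all $t\geq 0$*
$$
\|u(t)\|_{X^s}\le Ce^{-\lambda t},\qquad
\|h(t)-n(t)\|_{X^{s-1}}\le C\varepsilon e^{-\lambda t}+e^{-t/(2\varepsilon^2)}\|u_0^\perp\|_{H^{s-1}}.
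$$
*The order $\varepsilon$ is optimal for every fixed datum with $\rho(0)\not\equiv1$.*

Taking $\beta=1$, $\lambda=1/2$, $s=4$ gives the estimate of [20] without any smallness assumption on the data.

Let $F_{N,k}(t)$ be the law of $(Z_1,\dots,Z_k)$ at time $t$.

**Theorem B (chaos uniformly in time and in $\varepsilon$).** *Consider the diffusive scaling on $\mathbb T^3$ with $\beta>0$. There is $\alpha=\alpha(\beta)>0$, and for every $R$ there are $\varepsilon_0,C>0$, such that the following holds. If $\|h_0\|_{H^1}+\|h_0\|_{L^4}\le R$, then for all $1\le k\le N$*
$$
\sup_{0<\varepsilon\le\varepsilon_0}\ \sup_{t\ge0}\ \|F_{N,k}(t)-f(t)^{\otimes k}\|_{TV}\le C\sqrt k\,N^{-\alpha}.
$$
*Consequently, by Theorem A,*
$$
\|F_{N,k}(t)-(n(t)M)^{\otimes k}\|_{TV}\le C\sqrt k\,N^{-\alpha}+Ck\big(\varepsilon e^{-\beta t/2}+e^{-t/(2\varepsilon^2)}\big).
$$

Thus (1.3) follows from (1.1) for all times, with no relation imposed between $N\to\infty$ and $\varepsilon\to0$.

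**Theorem C (Vlasov–Poisson, and gravity).** *Let $\beta\neq0$ have either sign, let $a=1$, and let $f_0\in C_c^\infty(\mathbb T^3\times\mathbb R^3)$. Consider either of the following cases.*

1. *$\gamma=N^{-p}$ with $0<p<2/9$, and $f$ solves the Vlasov–Poisson equation. Put $b_0=\min(p,1/9)$.*
2. *$\gamma>0$ is fixed, and $f$ solves (1.2). Put $b_0=1/9$.*

*Assume that the field $E$ of $f$ is smooth on $[0,T]\times\mathbb T^3$. Let $\bar Z_i$ solve (1.1) with the interaction force replaced by $E(t,\bar X_i)$, with the same initial point and noise as $Z_i$. Then for every $b<b_0$, with probability tending to $1$, no collision occurs on $[0,T]$ and*
$$
\frac1N\sum_i\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|\le N^{-b}.
$$
*In particular $\frac1N\sum_i\delta_{Z_i(t)}\to f(t)$ in probability, in the 1-Wasserstein distance, uniformly on $[0,T]$.*

For global classical solutions of the periodic Vlasov–Poisson equation, see [2].

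The derivation of Vlasov–Poisson with no noise at all is not achieved here. The exponents $\alpha$ and $2/9$ are not claimed to be optimal, and $\varepsilon_0$ depends on $R$.

### Methods and credit

Theorem A uses a hypocoercive functional, as in [7, 1], and a bootstrap against the limit equation, as in [3]. The weighted hierarchy estimate comes from [4]. Conditioning the initial law, splitting the potential and clipping the far field come from [15, 16]. We also use the relative entropy method [14] with a potential-weighted reference [5], and the second-order Gronwall argument of [17].

The new ingredients are:

- a hierarchy bound that depends on $(a,\gamma)$ only through $a^2/\gamma$, and that allows attraction;
- a bound on the clipped force error that is *linear* in the entropy and uniform in the splitting scale;
- the use of the $N$-body free energy after a time of order $\log N$;
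- an angular momentum argument that excludes deep gravitational encounters.

## 2. Proof of Theorem A

Let $\nabla_v^*=v-\nabla_v$ be the adjoint of $\nabla_v$ in $L^2(M)$. Equation (1.2) reads
$$
\partial_tu+\varepsilon^{-1}v\cdot\nabla_xu+\varepsilon^{-2}\nabla_v^*\cdot\nabla_vu-\varepsilon^{-1}v\cdot E[u]=\varepsilon^{-1}\nabla_v^*\cdot S, \tag{2.1}
$$
with $S=E[u]\,u$. For general $S$, the moments $j=\int vuM\,dv$ and $P=\int(v\otimes v-I)uM\,dv$ satisfy
$$
\varepsilon\partial_tm=-\operatorname{div}j,\qquad
\varepsilon\partial_tj=-\nabla m-\operatorname{div}P-\varepsilon^{-1}j+E+\int SM\,dv. \tag{2.2}
$$

**Lemma 2.1.** *Let $0<\lambda<\beta$. For all small $\varepsilon$ and every $\sigma\ge0$, solutions of (2.1) with a given source $S$ satisfy*
$$
e^{2\lambda t}\|u(t)\|_{X^\sigma}^2+\int_0^te^{2\lambda t'}\|\varepsilon^{-1}\nabla_vu\|_{H^\sigma}^2\,dt'
\le C\|u_0\|_{X^\sigma}^2+C\int_0^te^{2\lambda t'}\|S\|_{H^\sigma}^2\,dt'.
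$$

*Proof.* Fix a Fourier mode $\xi\ne0$ and set
$$
\omega^2=|\xi|^2+\beta,\quad z=\frac{\omega\hat m}{|\xi|},\quad J=\frac{i\xi\cdot\hat j}{|\xi|},\quad
\mathcal E=|z|^2+\|\hat u^\perp\|^2,\quad d=\frac{\|\nabla_v\hat u\|}{\varepsilon},\quad \varsigma=\|\hat S\|.
$$
Then $\mathcal E$ is the contribution of this mode to $\|u\|_{X^0}^2$. The Gaussian Poincaré inequality gives $|J|\le\|\hat u^\perp\|\le\varepsilon d$. Integration by parts gives $|\xi\cdot\hat P\xi|\le|\xi|^2\varepsilon d$. The energy identity and (2.2) therefore yield
$$
\mathcal E'\le-d^2+\varsigma^2,\qquad z'=-\frac\omega\varepsilon J,\qquad
J'=\frac\omega\varepsilon z-\frac J{\varepsilon^2}+\frac Q\varepsilon,\qquad |Q|\le\varepsilon\omega d+\varsigma .
$$
It suffices to find $\mathcal L$, uniformly comparable to $\mathcal E$, such that
$$
\mathcal L'+2\lambda\mathcal L+cd^2\le C\varsigma^2. \tag{2.3}
$$
Let $\omega_0$ be a large constant and assume $\varepsilon\le1/\omega_0$.

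If $\omega\ge\omega_0$, put
$$
\Gamma=\frac{\omega^2}{12(1+\varepsilon^2\omega^2)}\ge\frac{\omega_0^2}{24},\qquad \mathcal L=\mathcal E-\frac{2\varepsilon\Gamma}{\omega}\operatorname{Re}(z\bar J).
$$
Then $\mathcal E/2\le\mathcal L\le2\mathcal E$, and
$$
\mathcal L'\le-d^2+\varsigma^2+2\Gamma|J|^2-2\Gamma|z|^2+\frac{2\Gamma}\omega|z|\big((1+\varepsilon\omega)d+\varsigma\big)
\le-\frac{d^2}2-\Gamma|z|^2+2\varsigma^2.
$$
Since $d^2\ge\omega_0^2\|\hat u^\perp\|^2$, this gives (2.3) for large $\omega_0$.

If $\omega\le\omega_0$, put $\zeta=z-\varepsilon\omega J$. Then
$$
\zeta'+\omega^2\zeta=-\varepsilon\omega^3J-\omega Q=O(\varepsilon d+\varsigma).
$$
For $\lambda<\lambda'<\beta$ we get $(|\zeta|^2)'\le-2\lambda'|\zeta|^2+C(\varepsilon^2d^2+\varsigma^2)$. Also $\mathcal E\le2|\zeta|^2+C\varepsilon^2d^2$. Hence $\mathcal L=|\zeta|^2+\frac{\lambda'-\lambda}{2\lambda}\mathcal E$ satisfies (2.3) for small $\varepsilon$.

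For the mode $\xi=0$ on the torus, take $\mathcal L=\|\hat u^\perp\|^2\le\varepsilon^2d^2$. ∎

The parabolic analogue is immediate in Fourier variables. If $\partial_ty=(\Delta-\beta)y+\operatorname{div}S$, then
$$
e^{2\lambda t}\|y(t)\|_{X^\sigma}^2\le\|y(0)\|_{X^\sigma}^2+C\int_0^te^{2\lambda t'}\|S\|_{H^\sigma}^2\,dt'. \tag{2.4}
$$
We use $\|E[u]\|_{H^{\sigma+1}}\lesssim\|m\|_{X^\sigma}$ and the product law $H^{\sigma_1}\cdot H^{\sigma_2}\subset H^\sigma$, valid for $0\le\sigma\le\min(\sigma_1,\sigma_2)$ and $\sigma_1+\sigma_2>\sigma+3/2$. They give
$$
\|E[u]u\|_{H^s}\lesssim\|m\|_{X^{s-1/4}}\|u\|_{H^s}\quad(s\ge1),\qquad
\|E[u]u\|_{H^s}\lesssim\|m\|_{X^{s-1}}\|u\|_{H^s}\quad(s\ge2). \tag{2.5}
$$
The contraction principle now gives unique local solutions of (1.2) and (1.3) in $X^s$, which continue as long as their norms are bounded. The fields are bounded, so the $L^2$ estimate for the negative part gives $f,n\ge0$.

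**Step 1: the limit equation.** Let $\bar m=n-1\ge-1$. Since $\operatorname{div}\bar E=\beta\bar m$, for $p=2,4$ we have
$$
\frac d{dt}\int|\bar m|^p\le-\beta\int\big(p+(p-1)\bar m\big)|\bar m|^p\le-\beta\int|\bar m|^p.
$$
Hence $\|\bar E\|_\infty+\|\nabla\bar E\|_3\lesssim\|\bar m\|_2+\|\bar m\|_4\le Ce^{-\beta t/4}$, and so $\|\bar m\bar E\|_{H^1}\le Ce^{-\beta t/4}\|\bar m\|_{H^1}$. By (2.4) and Gronwall's lemma,
$$
\|\bar m(t)\|_{X^s}\le C_0e^{-\lambda t} \tag{2.6}
$$
for $s=1$. Higher $s$ follow by induction from the second bound in (2.5).

**Step 2: the density error.** Define
$$
\mathcal N(t)^2=\sup_{t'\le t}e^{2\lambda t'}\|u(t')\|_{X^s}^2+\int_0^te^{2\lambda t'}\|\varepsilon^{-1}\nabla_vu\|_{H^s}^2\,dt',
$$
and suppose $\mathcal N(T)\le\Theta$. Let $\Pi$ be the Fourier projection onto $|\xi|\le1/\varepsilon$, and put $y=\Pi(m-\varepsilon\operatorname{div}j-\bar m)$. For $t\le T$,
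$$
\|m-\bar m-y\|_{X^{s-1}}\le C_\Theta\,\varepsilon e^{-\lambda t},\qquad\|y(0)\|_{X^{s-1}}\le C\varepsilon .
$$
By (2.2),
$$
\partial_ty=(\Delta-\beta)y+\operatorname{div}\Pi\big[\varepsilon(\Delta-\beta)j+\operatorname{div}P-(m-\bar m)E-\bar m(E-\bar E)\big].
$$
After projection, the first two terms in the bracket have $H^{s-1}$ norm $\lesssim\|\nabla_vu\|_{H^s}$. They contribute at most $C\Theta^2\varepsilon^2$ to (2.4). By the product law, the last two have norm at most $C_\Theta e^{-\lambda t}\|m-\bar m\|_{X^{s-1}}$. Gronwall's lemma gives
$$
\|m-\bar m\|_{X^{s-1}}\le C_\Theta\,\varepsilon e^{-\lambda t}, \tag{2.7}
$$
with $C_\Theta$ independent of $T$.

**Step 3: closing the bootstrap.** Interpolate (2.7) with the $X^s$ bounds. For $\varepsilon\le\varepsilon_0(\Theta)$ this gives
$$
\|m\|_{X^{s-1/4}}\le(C_0+C_\Theta\varepsilon^{1/4})e^{-\lambda t}\le(C_0+1)e^{-\lambda t}.
$$
Lemma 2.1, (2.5) and Gronwall's lemma now give $\mathcal N(T)\le\Theta_0$, with $\Theta_0$ independent of $\Theta$ and $T$. Choose $\Theta=2\Theta_0$. By continuity, the solution is global and
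$$
\mathcal N(\infty)\le\Theta_0. \tag{2.8}
$$

**Step 4: the initial layer.** Testing (2.1) with $u^\perp$ in $H^{s-1}$ gives
$$
\tfrac12\tfrac d{dt}\|u^\perp\|^2+\varepsilon^{-2}\|\nabla_vu\|^2=\varepsilon^{-1}\langle\nabla_vu,\,E+Eu-\nabla m\rangle .
$$
Hence $\frac d{dt}\|u^\perp\|^2+\varepsilon^{-2}\|u^\perp\|^2\le Ce^{-2\lambda t}$. Together with (2.7), this proves the error estimate.

**Step 5: optimality.** If $\bar m(0)\ne0$, there are $0<t_1<t_2$ with $\bar m(t_1)\ne\bar m(t_2)$. By (2.2) and (2.7),
$$
\|\bar m(t_2)-\bar m(t_1)\|_{H^{-1}}\le C\varepsilon+\frac{t_2-t_1}\varepsilon\sup_{[t_1,t_2]}\|u^\perp\|_{L^2}.
$$
Since $\|u^\perp\|_{L^2}\le\|h-n\|_{L^2}$, the error on $[t_1,t_2]$ is at least $c\varepsilon$ for small $\varepsilon$. ∎

We record two further consequences of Lemma 2.1, (2.5) and Gronwall's lemma. Two solutions as above satisfy
$$
\sup_t\|u-u'\|_{X^s}\le C\|u_0-u_0'\|_{X^s}. \tag{2.9}
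$$
Also, higher regularity in $x$ propagates without decreasing $\varepsilon_0$.

## 3. Bounds on marginals

From now on the domain is $\mathbb T^3$, $N$ is large, and $\mu=\frac1N\sum_i\delta_{X_i}$. Fix a smooth $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Write $q'=q/(q-1)$.

**Splitting the potential.** Let $\chi_r$ be a smooth radial mollifier supported in $|x|\le r<1/4$, with nonnegative Fourier transform. Put $g_r=g*\chi_r$ and $K_r=-\nabla g_r$. Then
$$
g=g_r+w_r-\int w_r,\qquad w_r=\frac\beta{4\pi}\big(|x|^{-1}-\chi_r*|x|^{-1}\big).
$$
By Newton's theorem, $w_r$ is radial, has the sign of $\beta$, and is supported in $|x|\le r$. Moreover $|\nabla^lg_r|\lesssim(|x|+r)^{-1-l}$.

For $0<d<r$ let $w=(1-\psi(2|x|/d))\,w_r$. This function is smooth, equals $w_r$ for $|x|\ge d$, and satisfies $|\nabla^lw|\lesssim(|x|+d)^{-1-l}$. Uniformly in $d$ and in $q\ge4$,
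$$
\|\nabla w\|_{q'}\lesssim r^{1-3/q},\qquad\|w\|_2^2\lesssim r,\qquad\|w\|_1\lesssim r^2. \tag{3.1}
$$
Set
$$
W_k=\frac1N\sum_{i<j\le k}w(x_i-x_j),\qquad P_i=\frac1N\sum_{j\le N,\ j\ne i}|w(x_i-x_j)|.
$$

**The initial law.** Let $r$ be small. Under $f_0^{\otimes N}$ and given $X_1$, the variable $P_1$ has mean at most $\|w\|_2\|\rho_0\|_2\le1/2$ and variance at most $N^{-1}(w^2*\rho_0)(X_1)$. Chebyshev's inequality and a union bound give $\mathbb P(\max_i P_i>1)\le4\|w\|_2^2\|\rho_0\|_2^2\le Cr$.

Let $F^0$ be the probability density proportional to $f_0^{\otimes N}\prod_i\psi(P_i)$. Then
$$
\|F^0-f_0^{\otimes N}\|_{TV}\le Cr,\qquad F^0\le2f_0^{\otimes N},\qquad P_i\le 2\ \text{ and }\ |W_k|\le k\ \text{ on }\operatorname{supp}F^0. \tag{3.2}
$$

**The clipped system.** Given a field $E$ that is smooth in $x$ and a continuous level $\delta(t)>0$, put
$$
D=K_r*\mu-E,\qquad \operatorname{cl}(y)=\psi(2|y|/\delta)\,y.
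$$
Starting from $F^0$, consider
$$
dX_i=aV_i\,dt,\qquad dV_i=a\big[E(X_i)+\operatorname{cl}(D(X_i))-\nabla_{x_i}W_N\big]dt-\gamma V_i\,dt+\sqrt{2\gamma}\,dB_i. \tag{3.3}
$$
This coincides with (1.1) as long as $\|D\|_\infty\le\delta/2$ and all pair distances exceed $d$.

In our applications $h_0$ is smooth with bounded derivatives. For fixed parameters the forces in (3.3) are smooth and bounded. By the Feynman–Kac formula, the densities divided by $M^{\otimes N}$ are then smooth, and they and their derivatives grow at most exponentially in the velocities. This justifies the integrations by parts below.

Let $U(t,x)\ge0$ be smooth with $\partial_tU\le0$. For $q\ge4$ define
$$
\eta(t)=\|E+\nabla U\|_\infty+\delta(t),\qquad G_k=e^{-W_k}\prod_{i\le k}M(v_i)e^{-U(t,x_i)},
$$
$$
A(t)=4e^{1+\|U(0)\|_\infty}\|h_0\|_{L^q}\exp\Big(\frac{2qa^2}\gamma\int_0^t\eta^2\Big).
$$

**Lemma 3.1.** *Consider either of the following cases.*

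- *(i) $\beta>0$, $L_1=0$ and $\tau=\infty$.*
- *(ii) $\beta\ne0$, $L_1\ge3$ and $\tau=\inf\{t:\max_iP_i\ge L_1\}$.*

*Suppose that $2e^{2L_1}\|\nabla w\|_{q'}A(t)\le\eta(t)$ on $[0,T]$. Then for $t\le T$, $k\le N$ and $\Phi\ge0$, the solution of (3.3) satisfies*
$$
\mathbb E\big[1_{t<\tau}\Phi(Z_1,\dots,Z_k)\big]\le A(t)^k\|\Phi\|_{L^{q'}(G_k)}. \tag{3.4}
$$

*Proof.* In case (ii), kill the process at rate $\Lambda\sum_i(1-\psi(P_i/L_1))$, and let
$$
\mathcal B_k=\Big\{\tfrac1N\sum_{j<k}|w(x_k-x_j)|\ge2L_1\Big\}.
$$
The killing rate is zero before $\tau$ and is at least $\Lambda$ on $\mathcal B_k$. In case (i) there is no killing and $\mathcal B_k=\emptyset$.

Let $F_k$ be the marginals of the density of the surviving process, and put
$$
h_k=F_k/G_k,\qquad Y_k=\int h_k^qG_k,\qquad Y_k^{\mathcal B}=\int_{\mathcal B_k}h_k^qG_k.
$$
By Hölder's inequality it suffices to prove $Y_k\le A^{qk}$.

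Let $\mathcal A_k$ be the $k$-particle forward operator with forces $-\nabla U(x_i)-\nabla_{x_i}W_k$. Then $\mathcal A_kG_k=0$ and $\partial_tG_k\ge0$. Integrating out the other particles gives
$$
\partial_tF_k\le\mathcal A_kF_k-a\sum_{i\le k}\operatorname{div}_{v_i}\big(G_k(c_ih_k+R_i)\big)-\Lambda1_{\mathcal B_k}F_k .
$$
Here $c_i$ is a conditional expectation of $E+\nabla U+\operatorname{cl}(D)$ at $X_i$, so $|c_i|\le\eta$, and
$$
R_i=-\frac{N-k}N\int\nabla w(x_i-x_{k+1})\,h_{k+1}\frac{G_{k+1}}{G_k}\,dz_{k+1}.
$$
Multiply by $qh_k^{q-1}$ and integrate. The operator $\mathcal A_k$ contributes $-\gamma q(q-1)\int h_k^{q-2}|\nabla_vh_k|^2G_k$. Completing the square, and writing $\nu=q^2a^2\eta^2/\gamma$, we get
$$
Y_k'+\Lambda Y_k^{\mathcal B}\le\frac{q^2a^2}{4\gamma}\sum_i\int h_k^{q-2}|c_ih_k+R_i|^2G_k
\le\nu\sum_{i\le k}\Big(Y_k+\int|R_i/\eta|^qG_k\Big).
$$

Outside $\mathcal B_{k+1}$ we have $G_{k+1}/G_k\le e^{2L_1}M(v_{k+1})$. Everywhere, this ratio is at most $C_*M(v_{k+1})$, where $C_*$ denotes constants that may depend on all parameters except $\Lambda$. Split $R_i$ into these two regions and apply Hölder's inequality:
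$$
\int|R_i/\eta|^qG_k\le\Big(\frac{2e^{2L_1}\|\nabla w\|_{q'}}\eta\Big)^qY_{k+1}+C_*Y_{k+1}^{\mathcal B}\le A^{-q}Y_{k+1}+C_*Y_{k+1}^{\mathcal B}.
$$
Terms with index $N+1$ are zero.

Put $z=A^{-q}$, so that $z'=-2\nu z$. For $\Lambda$ large,
$$
\frac d{dt}\sum_{k=1}^Nz^kY_k\le\nu\sum_kk\big(z^{k+1}Y_{k+1}-z^kY_k\big)+(C_*-\Lambda)\sum_kz^kY_k^{\mathcal B}\le0.
$$
By (3.2), $Y_k(0)\le(A(0)/2)^{qk}$. The sum is therefore at most $1$ initially, and hence on all of $[0,T]$. ∎

**A concentration bound.** Put $A_*=e^{L_1}A(t)$. Before $\tau$ we have $W_k\ge-kL_1$. So for a function $0\le\varphi(x)\le\varphi_*$, (3.4) gives
$$
\mathbb E\Big[1_{t<\tau}\prod_{i\le k}\varphi(X_i)\Big]\le(A_*\|\varphi\|_{q'})^k.
$$
For $\vartheta>0$ we have $e^{\vartheta y}\le1+e^\vartheta y$ on $[0,1]$. Expanding the product over all particles yields
$$
\mathbb E\Big[1_{t<\tau}\exp\Big(\frac\vartheta{\varphi_*}\sum_i\varphi(X_i)\Big)\Big]\le\exp\Big(\frac{Ne^\vartheta A_*\|\varphi\|_{q'}}{\varphi_*}\Big). \tag{3.5}
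$$
With $\vartheta=1$, this gives for every $y>0$
$$
\mathbb P\Big(t<\tau,\ \int\varphi\,d\mu>3A_*\|\varphi\|_{q'}+y\Big)\le e^{-Ny/\varphi_*}. \tag{3.6}
$$

## 4. Proof of Theorem B

We write $H(\cdot|\cdot)$ for relative entropy and use the following standard facts:

- $\int\Phi\,dF\le H(F|G)+\log\int e^\Phi dG$.
- $F(\mathcal S)\le(H(F|G)+\log2)/\log(1/G(\mathcal S))$ for every event $\mathcal S$.
- For symmetric $F$, $H(F_1|f)\le N^{-1}H(F|f^{\otimes N})$.

For symmetric $F$, subadditivity and Pinsker's inequality also give
$$
\|F_k-f^{\otimes k}\|_{TV}^2\le\frac{4k}NH(F|f^{\otimes N}). \tag{4.1}
$$

**Step 0: reductions.** We may assume $N\ge N_0(R)$. Replace $h_0$ by a smooth normalized function that is constant for large $|v|$, is at least $N^{-2}$, and lies within $C_RN^{-2}$ of $h_0$ in $H^1\cap L^4$. This changes the particle law by $O(1/N)$ in total variation at all times. By (2.9), it changes $f^{\otimes k}$ by $O(1/N)$ as well.

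Repulsive particles almost surely never collide, because the total energy is bounded below and has drift at most $3N\gamma$. So it suffices to treat the smooth pair potential $g_r+w$, with constants independent of $d$, and then let $d\to0$.

Theorem A and (2.8), with $s=1$ and $\lambda=\beta/2$, give
$$
\|E\|_\infty+\|\rho-1\|_4+\|u\|_{L^2}\le C_Re^{-\lambda t},\qquad\int_0^\infty\|j/\varepsilon\|_2^2\,dt\le C_R. \tag{4.2}
$$
Choose
$$
r=\lceil N^{1/4}\rceil^{-1},\qquad q=4,\qquad\delta=1,\qquad U=0,\qquad T=c\log N.
$$
Write $X\preceq Y$ if $X\le C_Re^{CT}Y$ with $C$ depending only on $\beta$. We take $c=c(\beta)$ so small that each of the finitely many factors $e^{CT}$ below is at most $N^{10^{-5}}$.

In the diffusive scaling $a^2/\gamma=1$, so $A(T)\preceq1$ uniformly in $\varepsilon$. By (3.1), Lemma 3.1(i) applies on $[0,T]$. Let $F(t)$ be the law of (3.3).

**Step 1: the force error is linear in the entropy.** We claim that
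$$
\mathbb E\sum_i\min\big(1,|D(X_i)|^2\big)\le C_\beta\|\rho\|_4^2\Big(H(F|f^{\otimes N})+r^{-3}\log(N+1)+Nr^{1/2}\Big). \tag{4.3}
$$
Partition the torus into cubes $Q$ of side $r$. Let $\hat\mu$ and $\hat\rho$ be the densities obtained by averaging $\mu$ and $\rho$ over these cubes. Let $I$ denote convolution with $|x|^{-2}$. For each cube,
$$
\Big|\int_QK_r(X_i-\cdot)\,d(\mu-\rho)\Big|\le|\mu(Q)-\rho(Q)|\sup_Q|K_r(X_i-\cdot)|+\rho(Q)\operatorname*{osc}_QK_r(X_i-\cdot).
$$
Both $r(|x|+r)^{-3}$ and $K-K_r$ have $L^{4/3}$ norm $\lesssim r^{1/4}$. Summing over the cubes, we find for every $x$ in the cube containing $X_i$ that
$$
|D(X_i)|\lesssim I|\hat\mu-\hat\rho|(x)+r^{1/4}\|\rho\|_4 .
$$

Put $\theta=\sqrt{\hat\mu}-\sqrt{\hat\rho}$. Then $|\hat\mu-\hat\rho|\le\theta^2+2|\theta|\sqrt{\hat\rho}$. By Cauchy–Schwarz, $\big(I(|\theta|\sqrt{\hat\rho})\big)^2\le I(\theta^2)\,I\hat\rho$. Since $\|I\hat\rho\|_\infty\lesssim\|\rho\|_4$, $\|\rho\|_4\ge 1$ and $\min(1,y^2)\le y$ for $y\ge 0$, we obtain
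$$
\min\big(1,(I|\hat\mu-\hat\rho|)^2\big)\lesssim\min\big(1,\|\rho\|_4\,I(\theta^2)\big).
$$
Integrate this against $\hat\mu\le2\theta^2+2\hat\rho$. Use the bound $1$ against $\theta^2$, and use $\int\hat\rho\,I(\theta^2)=\int\theta^2I\hat\rho$ for the other part. This gives
$$
\frac1N\sum_i\min(1,|D(X_i)|^2)\lesssim\|\rho\|_4^2\big(\|\theta\|_2^2+r^{1/2}\big).
$$

The histogram $\hat\mu$ takes at most $(N+1)^{r^{-3}}$ values. Under $f^{\otimes N}$, each value has probability at most $e^{-NH(\hat\mu|\hat\rho)}\le e^{-N\|\theta\|_2^2}$. Hence
$$
\int e^{N\|\theta\|_2^2}f^{\otimes N}\le(N+1)^{r^{-3}},
$$
and the entropy inequality proves (4.3).

**Step 2: entropy up to time $T$.** Let $\xi=\varepsilon^{-1}\nabla_v\log h$. Equation (2.1) gives
$$
\frac d{dt}\int M\log h=\int M\big(|\xi|^2-E\cdot\xi\big).
$$
We have $\int M\log h\le0$ by Jensen's inequality, and $h_0\ge N^{-2}$. Therefore
$$
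\int_0^T\|\xi\|_{L^2}^2\,dt\le4\log N+C_R. \tag{4.4}
$$

Set $\Gamma=f^{\otimes N}e^{-W_N}$ and
$$
\mathcal H=\int F\log\frac F\Gamma=H(F|f^{\otimes N})+\mathbb EW_N\ \ge\ H(F|f^{\otimes N}).
$$
Let $\mathcal A$ be the forward operator of (3.3) without the clipped term. Direct differentiation gives
$$
\mathcal A\Gamma=\partial_t\Gamma+\Gamma\sum_i\nabla_{x_i}W_N\cdot\xi(z_i).
$$
With $\omega_i=\varepsilon^{-1}\nabla_{v_i}\log(F/\Gamma)$, it follows that
$$
\mathcal H'=\sum_i\mathbb E\Big[-|\omega_i|^2+\omega_i\cdot\operatorname{cl}(D(X_i))+\nabla_{x_i}W_N\cdot\xi(Z_i)\Big].
$$
Complete the square in the first two terms and apply (4.3). Bound the last term by (3.4) with $k=2$, using $G_2\le M^{\otimes2}$. We obtain
$$
\mathcal H'\le C_\beta\|\rho\|_4^2\big(\mathcal H+r^{-3}\log(N+1)+Nr^{1/2}\big)+C_\beta NA^2r^{1/4}\|\xi\|_{L^2}.
$$
By (3.1) and (3.2), $\mathcal H(0)\le\log2+C_RNr^2$. By (4.2), $\int_0^T\|\rho\|_4^2\le T+C_R$. Gronwall's lemma and (4.4) now give
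$$
\sup_{t\le T}\mathcal H(t)\preceq N^{1-1/20}. \tag{4.5}
$$

**Step 3: the clipping is inactive.** We first need a modulus of continuity that is uniform in $\varepsilon$. For $t\geq 0$, let $Y_i(t)$ be the integral over $[0,t]$ of the bracket in (3.3), plus $\sqrt2B_i(t)$. Set $Y_i=0$ for $t<0$. Solving the linear part of (3.3) gives
$$
X_i(t)-X_i(0)=\varepsilon(1-e^{-t/\varepsilon^2})V_i(0)+\int_0^\infty\varepsilon^{-2}e^{-t'/\varepsilon^2}Y_i(t-t')\,dt'.
$$
The first term is $\frac12$-Hölder with constant $|V_i(0)|$. The second is an average of translates of $Y_i$. By (3.4),
$$
\mathbb E|\nabla_{x_i}W_N|^{10/9}\le A^2\big\||\nabla w|^{10/9}\big\|_{4/3}\preceq1.
$$
Hölder's inequality in time therefore shows that
$$
\Xi=\frac1N\sum_i\ \sup_{t,t'\le T,\ 0<|t-t'|\le1}\frac{|X_i(t)-X_i(t')|}{|t-t'|^{1/10}}
$$
satisfies $\mathbb E\,\Xi\preceq1$.

Let $\ell=N^{-1/2000}$. Outside an event of probability $\preceq\ell$ we have $\Xi\le1/\ell$. In that case, for Lipschitz $\varphi$ and $|t-t'|\le1$,
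$$
|\varphi*\mu_t(x)-\varphi*\mu_{t'}(x')|\le\operatorname{Lip}(\varphi)\big(|x-x'|+\ell^{-1}|t-t'|^{1/10}\big). \tag{4.6}
$$
The same bound holds for $\rho$, by (2.2) and (4.2). Now decompose
$$
D=(K_r-K_\ell)*\mu+K_\ell*(\mu-\rho)+(K_\ell-K)*\rho .
$$
The third term is $\preceq\ell^{1/4}$.

For the first term, apply (3.6) to translates of $|K_r-K_\ell|$. At each $(t,x)$ this term is $\preceq\ell^{1/4}$, except with probability $\exp(-c'Nr^2\ell)$. A net of polynomial size and (4.6) make the bound uniform in $(t,x)$.

For the second term, Hoeffding's inequality shows that under $f^{\otimes N}$ its modulus exceeds $\ell$ at a given point with probability at most $6e^{-c'N\ell^6}$. By (4.5), the probability under $F$ is $\preceq\ell^{-6}N^{-1/20}$. Since $\operatorname{Lip}(K_\ell)\lesssim\ell^{-3}$, a net of mesh $\ell^4$ in space and $\ell^{50}$ in time suffices. The union bound is $\preceq\ell^{-68}N^{-1/20}\le\ell$.

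Thus $\sup_{t\le T}\|D\|_\infty\le1/2$ outside an event of probability $\preceq\ell$.

After time $T$, continue $F$ with the unclipped dynamics. Coupling through the same noise and using (3.2), we get
$$
\sup_{t\ge0}\|F(t)-F_{N,N}(t)\|_{TV}\preceq\ell. \tag{4.7}
$$
Together with (4.1) and (4.5), this proves the theorem for $t\le T$.

**Step 4: times $t\ge T$.** Let $\mathcal U=\frac1N\sum_{i<j}(g_r+w)(x_i-x_j)$ and
$$
\mathcal F(t)=H(F(t)|M^{\otimes N})+\mathbb E\,\mathcal U .
$$
Up to a constant, $\mathcal F$ is the entropy relative to the invariant Gibbs measure. It is therefore nonincreasing for $t\ge T$. Since $g_r$ is positive definite and $w\ge0$, we also have $\mathcal U\ge-g_r(0)/2\ge-C/r$.

At time $T$, the entropy inequality gives
$$
H(F|M^{\otimes N})=H(F|f^{\otimes N})+N\int F_1\log h\le2\mathcal H+N\log\int h^2M\le2\mathcal H+N\|u\|_{L^2}^2.
$$

Let $\rho_2$ be the spatial marginal of $F_2(T)$. By (3.4) and duality, $\|\rho_2\|_4\le A^2$. By (4.1) and (4.5), $\|\rho_2-\rho^{\otimes2}\|_1\preceq N^{-1/40}$. Interpolation gives $\|\rho_2-\rho^{\otimes2}\|_2\preceq N^{-1/120}$.

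We have $g\in L^2$, $g_r+w\le g+Cr^2$ and $\iint g(x-y)\rho(x)\rho(y)=\beta^{-1}\|E\|_2^2$. Hence, at time $T$,
$$
N^{-1}\mathbb E\,\mathcal U\le C_Re^{CT}N^{-1/120}+\beta^{-1}\|E(T)\|_2^2 .
$$
Combining these bounds with (4.2), for all $t\ge T$,
$$
N^{-1}H(F(t)|M^{\otimes N})\le C_R\big(e^{CT}N^{-1/120}+N^{-2\lambda c}\big).
$$
Also $H(f(t)|M)\le\|u(t)\|_{L^2}^2\le C_RN^{-2\lambda c}$.

By (4.1), both $F_k(t)$ and $f(t)^{\otimes k}$ lie within $C_R\sqrt k\,N^{-\alpha}$ of $M^{\otimes k}$, where $\alpha=\min(\lambda c,10^{-4})$. Estimate (4.7) completes the proof. ∎

## 5. Proof of Theorem C

In case 2 put $p=0$. Fix $b\in(p/2,b_0)$. It suffices to prove the bound $N^{-b+o(1)}$, since $b$ may be taken arbitrarily close to $b_0$.

Fix a large constant $L$. We will let $N\to\infty$ first and then $L\to\infty$. Constants $C$ may depend on $f$, $T$, $\beta$ and, in case 2, on $\gamma$, but not on $N$ or $L$. Constants $C_L$ may also depend on $L$. In (3.3) choose
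$$
r=N^{-4/9},\quad d=\frac1{NL},\quad q=\log N,\quad\omega=(\log N)^{2/3},\quad\delta(t)=N^{-b}(\log N)^2e^{\omega t}.
$$
The choice of $q$ makes factors $N^{O(1/q)}$ bounded.

Choose $U$ with $E=-\nabla U$. By adding a function of time we arrange $U\ge0$ and $\partial_tU\le0$. Then $\eta=\delta$, and
$$
q\gamma^{-1}\delta(T)^2\le N^{p-2b+o(1)}\to0.
$$
Hence $A(T)\le C$, *independently of $L$*. Since $\|\nabla w\|_{q'}\lesssim r\ll\delta$, Lemma 3.1(ii) applies for large $N$. We take $L_1=C_0L+3$, where $C_0$ depends only on $\beta$ and is fixed in Step 2.

By (3.2), we may start both $Z$ and $\bar Z$ from $F^0$. Probabilities for $\bar Z$ are then at most twice their values for independent initial data. Until Step 5, $Z$ denotes the solution of (3.3).

**Step 1: the reference particles.** Let $\bar f$ be the law of one reference particle started from $f_0$, and let $\bar\rho$ be its spatial density. The function $Me^{-U}$ is a supersolution of the linear equation for $\bar f$, so $\|\bar\rho\|_\infty\le C$.

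In case 2, $\bar f=f$. In case 1, $f$ is smooth and compactly supported. The difference $\bar f-f$ solves the same linear equation with source $\gamma\operatorname{div}_v(\nabla_vf+vf)$, so comparison gives $|\bar f-f|\le C\gamma M$. In both cases,
$$
\|K_r*\bar\rho-E\|_\infty\le CN^{-b}. \tag{5.1}
$$

**Step 2: four events of probability $1-o(1)$.** All forces are at most $C_LN^2$. So with probability $1-o(1)$, all speeds stay below $N^3$. It then suffices to check the pointwise bounds below on a space-time net of mesh $N^{-10}$, which has $O(N^{40})$ points. For $0<t\le\tau$ we use the last net time strictly before $t$.

Let $\bar\mu=\frac1N\sum_j\delta_{\bar X_j}$. With probability $1-o(1)$, the following hold for all $x$ and all $t\le T\wedge\tau$.

**(a)** *For every $s\ge N^{-b}$,*
$$
\int_{|x-y|\le s}(|x-y|+r)^{-2}\,(\mu+\bar\mu)(dy)\le C_Ls.
$$
*In particular $\bar\mu(B(x,s))\le C_Ls^3$.*

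Indeed, for dyadic $s\le1$ the integrand has $L^{q'}$ norm $\lesssim s$ and is at most $r^{-2}$. By (3.6), the failure probability at a net point is at most $\exp(-N^{1/9-b})$. The same argument applies to the independent reference particles.

**(b)** $|K_r*\bar\mu-E|\le CN^{-b}$.

The variables $K_r(x-\bar X_j)$ are $O(r^{-2})$ and have second moment $O(r^{-1})$. Bernstein's inequality bounds the probability of a deviation $N^{-b}$ by $C\exp(-cN^{1/9-b})$. Now use (5.1).

**(c)** $\tau>T$.

Apply (3.5) with
$$
\varphi(y)=(|x-y|+d)^{-1}1_{|x-y|\le2r},\qquad\varphi_*=1/d,\qquad\vartheta=\tfrac12\log N.
$$
Since $\|\varphi\|_{q'}\lesssim r^2$, the right side of (3.5) is at most $\exp(C_LN^{1/2-8/9})\le2$. Thus $\sum_j\varphi(X_j)\le100/d$ at a given net point, except with probability $2N^{-50}$. It follows that $\max_iP_i\le C_0L<L_1$ up to time $T\wedge\tau$, with $C_0$ depending only on $\beta$. Hence $\tau>T$.

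**(d)** *The short-range impulses $S_i=\int_0^{T\wedge\tau}|\nabla_{x_i}W_N|\,dt$ satisfy $\frac1N\sum_iS_i\le N^{-4b}$.*

By (3.4), $\mathbb ES_i\le C_Lr$. Since $r\ll N^{-4b}$, the claim follows from Markov's inequality.

**Step 3: the clipping is inactive.** Work on these four events. The noise cancels in $Z_i-\bar Z_i$, so
$$
|X_i-\bar X_i|(t)\le\int_0^t(t-t')\big(C|X_i-\bar X_i|+\delta+|\nabla_{x_i}W_N|\big)\,dt'.
$$
Gronwall's lemma gives
$$
|X_i-\bar X_i|(t)\le C\big(\omega^{-2}\delta(t)+S_i\big),\qquad|V_i-\bar V_i|(t)\le C\big(\delta(t)+S_i\big). \tag{5.2}
$$

Call $i$ *exceptional* if $S_i>N^{-b}$. By (d), the exceptional particles form a fraction at most $N^{-3b}$. All other particles satisfy $|X_i-\bar X_i|\le s$, where
$$
s=C\big(\omega^{-2}\delta(t)+N^{-b}\big)\ge N^{-b}.
$$
Write $K_r=(K_r-K_s)+K_s$. We bound three contributions to $K_r*(\mu-\bar\mu)$.

- The kernel $K_r-K_s$ is supported in $|x|\le s$. By (a), it contributes at most $C_Ls$.
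- Through $K_s$, the exceptional particles contribute at most $CN^{-3b}s^{-2}\le Cs$.
- Through $K_s$, the other particles contribute at most $Cs\int(|x-y|+s)^{-3}\bar\mu(dy)\le C_Ls\log N$, again by (a).

Adding (b), for large $N$ and all $t\le T$,
$$
\|D(t)\|_\infty\le C_L\log N\,\big(\omega^{-2}\delta(t)+N^{-b}\big)\le C_L(\log N)^{-1/3}\delta(t)\le\delta(t)/2 .
$$

**Step 4: no pair enters the regularized core.** For the pair $(1,2)$, put
$$
y=N(X_1-X_2),\qquad v=V_1-V_2,\qquad\tilde w(y)=N^{-1}w(y/N).
$$
Then $|\tilde w|\lesssim(|y|+L^{-1})^{-1}$ and $|\nabla\tilde w|\lesssim L^2$. Define
$$
\Psi(y,v)=\psi(|y|)\,\psi\big(\tfrac12L^{1/3}|y\times v|\big)+\psi(L|y|)\big(1-\psi(L^{-2/3}|v|)\big).
$$
If $|X_1-X_2|\le d$, that is $|y|\le1/L$, then $\Psi\ge1$. Indeed, either $|v|\ge2L^{2/3}$ or $|y\times v|\le2L^{-1/3}$.

The Itô drift of $\Psi$ is $N\mathcal T\Psi+\mathcal R$, where $\mathcal T=v\cdot\nabla_y-2\nabla\tilde w\cdot\nabla_v$ and
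$$
|\mathcal R|\le C_L1_{|y|\le2}\Big(1+|v|+\frac1N\sum_{i=1,2}\sum_{j\ge3}|\nabla w(X_i-X_j)|\Big).
$$
For $k\le3$ we have $G_k\le C_LM^{\otimes k}$. So (3.4) gives $\mathbb E[1_{t<\tau}|\mathcal R|]\le C_LN^{-3}$.

Because $\tilde w$ is radial, angular momentum is conserved: $\mathcal T(y\times v)=0$. Therefore
$$
|\mathcal T\Psi|\lesssim|v|\,1_{1\le|y|\le2}\,1_{|y\times v|\le4L^{-1/3}}+L^2(1+|v|)\,1_{|y|\le2/L}\,1_{|v|\ge L^{2/3}}.
$$
On the first set, $G_2\le CM^{\otimes2}$, and two components of $v$ are $O(L^{-1/3})$. On the second set, $G_2\le e^{CL}M^{\otimes2}$, and we use the Gaussian tail of $v$. Thus
$$
\int|\mathcal T\Psi|^{q'}G_2\le CN^{-3}\big(L^{-2/3}+L^4e^{CL-L^{4/3}/8}\big)\le CN^{-3}L^{-2/3}.
$$
Since $q=\log N$ and $A\le C$, (3.4) gives for large $N$
$$
\mathbb E\big[1_{t<\tau}N|\mathcal T\Psi|\big]\le CN^{-2}L^{-2/3}.
$$

Initially $\mathbb E\Psi\le CN^{-3}$. Apply Dynkin's formula, stopped at the earlier of $T\wedge\tau$ and the first time that $|y|\le1/L$. Summing over all pairs gives
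$$
\mathbb P\Big(\min_{t\le T\wedge\tau}\ \min_{i\ne j}|X_i-X_j|\le d\Big)\le CL^{-2/3}+C_L/N .
$$

**Step 5: conclusion.** With probability at least $1-CL^{-2/3}-o(1)$, the solution of (3.3) solves (1.1) on $[0,T]$ without collision. By pathwise uniqueness it is the true trajectory. On this event, (5.2) and (d) give
$$
\frac1N\sum_i\sup_{t\le T}|Z_i-\bar Z_i|\le C\big(\delta(T)+N^{-4b}\big)=N^{-b+o(1)}.
$$
Letting $L\to\infty$ proves the main assertion.

It remains to identify the limit of the empirical measure. In case 2, this is the law of large numbers for the independent paths $\bar Z_i$. In case 1, the expected supremum distance between $\bar Z_i$ and the Vlasov characteristic starting from $Z_i(0)$ is $O(\sqrt\gamma)$. These characteristics are independent and have law $f(t)$ at time $t$, so the same law of large numbers applies. ∎
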